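\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[The Duffin--Schaeffer problem for general numerators]{The inhomogeneous Duffin--Schaeffer problem for general restrictions on the numerators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
He and Liao disproved the inhomogeneous Duffin--Schaeffer conjecture for nonzero rational shifts and for a residual set of shifts. We show that for an irrational shift $\theta$ it cannot be repaired by changing the coprimality condition. It fails for every rule that selects numerators in terms of $q$ and $\psi(q)$, provided their density is bounded below in terms of $\varphi(q)/q$. We also determine all pairs consisting of a real shift and a sieve of bounded dimension for which the Duffin--Schaeffer law holds. In particular, if $F$ is an integer polynomial with no fixed prime divisor, the law holds under the condition $\gcd(F(a),q)=1$ if and only if $\theta$ is rational and $F(-\theta)=0$. Finally, we give a negative answer to a question of Chow and Technau on shift-reduced fractions.
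\end{abstract}
\maketitle

\section{Introduction}

Let $\psi:\mathbb N\to[0,\infty)$. Khintchine \cite{Kh} proved that, for non-increasing $\psi$, the inequality $|qx-a|<\psi(q)$ has infinitely many solutions $(a,q)\in\mathbb Z\times\mathbb N$ for almost all or almost no $x$, according as $\sum\psi(q)$ diverges or converges. Duffin and Schaeffer \cite{DS} found that this is false for general $\psi$, because a rational number is counted once for each of its representations. They proposed to allow only numerators coprime to $q$, and to weight the series by the density $\varphi(q)/q$ of these numerators. Koukoulopoulos and Maynard \cite{KM} proved that this remedy works. The version with a shift appears in work of Ram\'irez \cite{Ra}.

\medskip
\noindent\textbf{Inhomogeneous Duffin--Schaeffer conjecture.}
\emph{If $\theta\in\mathbb R$ and $\sum_q\psi(q)\varphi(q)/q=\infty$, then for almost every $x$ there are infinitely many coprime pairs $(a,q)$ with $|qx-a-\theta|<\psi(q)$.}
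\medskip

He and Liao \cite{HL} disproved this for all nonzero rational $\theta$ and for a residual set of $\theta$. Counterexamples for certain shifts are also given in \cite{HMP}, as reported in \cite{TZ}. Earlier, Hauke and Ram\'irez \cite{HR} had found one in which the shift varies with $q$. If the coprimality condition is dropped and the series is kept, the statement is true for every $\theta$, by a preprint of OpenAI \cite{OAI}. That weak form has no matching convergence case.

One may suspect that $\gcd(a,q)=1$ is simply the wrong condition when $\theta\ne0$. For a reduced fraction $\theta=A/B$, Beresnevich, Hauke and Velani \cite{BHV} proved the conjecture with $\gcd(Ba+A,q)=1$ in its place. For irrational $\theta$, Chow and Technau \cite{CT} proposed the same condition with $A/B$ a convergent of $\theta$ depending on $q$. Conditions of this kind succeed in dimension two \cite{AHR,TZ}, and in \cite{TZ} the choice depends on the value $\psi(q)$. We ask which conditions succeed in dimension one.

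A \emph{rule} $\mathcal R$ assigns to each $q\in\mathbb N$ and $t>0$ a set $R(q,t)\subseteq\mathbb Z$ which is a union of residue classes modulo $q$. It may depend on $\theta$ in any way. Let $\rho(q,t)$ be the density of $R(q,t)$, and let $W_\theta(\mathcal R,\psi)$ be the set of $x\in[0,1]$ for which
\begin{equation}\label{eq:approx}
|qx-a-\theta|<\psi(q),\qquad a\in R(q,\psi(q)),
\end{equation}
has infinitely many solutions. Write $\lambda$ for Lebesgue measure. By the Borel--Cantelli lemma, $\lambda(W_\theta(\mathcal R,\psi))=0$ unless
\begin{equation}\label{eq:div}
\sum_{q:\,\psi(q)>0}\rho(q,\psi(q))\,\psi(q)=\infty.
\end{equation}
We say that $(\theta,\mathcal R)$ obeys the \emph{Duffin--Schaeffer law} if \eqref{eq:div} implies $\lambda(W_\theta(\mathcal R,\psi))=1$ for every $\psi$. We call $\mathcal R$ \emph{thick} if
\[
\inf\{\rho(q,t):\varphi(q)/q\ge c,\ t>0\}>0\qquad\text{for every }c\in(0,1).
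\]
For example, $\mathcal R$ is thick if $\rho(q,t)\gg(\varphi(q)/q)^\kappa$ for some $\kappa$.

\begin{theorem}\label{t:irr}
Let $\theta$ be irrational and let $\mathcal R$ be any thick rule. Then there is a function $\psi:\mathbb N\to[0,\frac12)$ satisfying \eqref{eq:div} for which $\lambda(W_\theta(\mathcal R,\psi))=0$.
\end{theorem}

\begin{remark}
It would not be enough to assume the lower bound for a single $c$. By \cite{OAI}, the rule that allows all numerators when $\varphi(q)/q\ge c$, and none otherwise, obeys the law for every $\theta$.
\end{remark}

\begin{remark}
Our denominators have the form $q=fP/p$. Here $f$ runs over divisors of a fixed integer, as in \cite{DS,HL}, and $P$ is a product of primes $p$ for which $p\theta$ is close to an integer. The denominators $P/p$ were used for unrestricted numerators by Hesseling and Ram\'irez \cite{HeR}, following \cite{Ra}. In our construction $\theta$ behaves at $q$ like a fraction with denominator $p$, and this fraction decides which numerators are redundant. We choose $P$ at random, so that the rule cannot tell which prime has been removed.
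\end{remark}

For rules given by a sieve we obtain a complete classification. A \emph{sieve rule} is specified by proper subsets $\Omega_p\subsetneq\mathbb Z/p\mathbb Z$, one for each prime, with $\kappa=\sup_p|\Omega_p|<\infty$. It does not depend on $t$, and is defined by
\[
R(q)=\{a: a\bmod p\notin\Omega_p\text{ for all }p\mid q\},\qquad
\rho(q)=\prod_{p\mid q}\Bigl(1-\frac{|\Omega_p|}p\Bigr).
\]
Since $\rho(q)\gg_\kappa(\varphi(q)/q)^\kappa$, every sieve rule is thick.

\begin{theorem}\label{t:sieve}
Let $\theta\in\mathbb R$ and let $\mathcal R$ be a sieve rule. Then $(\theta,\mathcal R)$ obeys the Duffin--Schaeffer law if and only if $\theta$ is rational, say $\theta=A/B$ in lowest terms with $B\ge1$, and
\begin{equation}\label{eq:crit}
\sum_{\substack{p\nmid B\\ -A/B\bmod p\,\notin\,\Omega_p}}\frac1p<\infty.
\end{equation}
In all other cases there is a function $\psi:\mathbb N\to[0,\frac12)$ satisfying \eqref{eq:div} for which $\lambda(W_\theta(\mathcal R,\psi))=0$.
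\end{theorem}

Thus a shift admits a thick rule obeying the law exactly when it is rational. Taking $\Omega_p$ to be the set of roots of a polynomial modulo $p$ gives the following.

\begin{corollary}
Let $F\in\mathbb Z[X]$, and suppose that no prime divides all values of $F$. The rule $\gcd(F(a),q)=1$ obeys the Duffin--Schaeffer law for the shift $\theta$ if and only if $\theta\in\mathbb Q$ and $F(-\theta)=0$.
\end{corollary}

The case $F=1$ recovers the existence of the counterexamples in \cite{DS,Ra} for a given shift, and $F=BX+A$ recovers the theorem of \cite{BHV}. The case $F=X$ says that the conjecture above holds only for $\theta=0$, which contains both theorems of \cite{HL}. The positive half of Theorem~\ref{t:sieve} extends the theorem of \cite{KM} to sieves of any bounded dimension. Its proof uses the bilinear estimate of \cite{KM}, in the form given by Hauke, Vazquez Saez and Walker \cite{HVW}.

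Our last result concerns the rule of Chow and Technau. Let $A_k/B_k$ be the convergents of $\theta$ and let $0<\eta<1$. Their rule $\mathcal R^\eta$ allows $a$ when $\gcd(B_ka+A_k,q)=1$, where $k$ is maximal with $B_k\le q^\eta$. Its density is at least $\varphi(q)/q$. They ask \cite[Question 1.23]{CT} whether, given $\theta$ and a positive $\psi$, there is an $\eta$ such that $W_\theta(\mathcal R^\eta,\psi)$ has measure $1$ or $0$ according as \eqref{eq:div} holds or fails. By Theorem~\ref{t:irr}, for irrational $\theta$ no single $\eta$ works for all $\psi$. The answer is negative even when $\eta$ may depend on $\psi$.

\begin{theorem}\label{t:CT}
Let $\theta$ be badly approximable. There is a function $\psi:\mathbb N\to(0,\frac12)$ with $\sum_q\psi(q)\varphi(q)/q=\infty$ such that $\lambda(W_\theta(\mathcal R^\eta,\psi))=0$ for every $\eta\in(0,1)$.
\end{theorem}

Throughout, $p$ and $\ell$ denote primes, $\omega(n)$ is the number of distinct prime factors of $n$, and $\|\cdot\|$ is the distance to the nearest integer.

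\section{Proof of Theorem \ref{t:irr}}\label{s:irr}

A \emph{block} is a finite set of denominators $q$ together with values $\psi(q)\in(0,\frac12)$. Its \emph{mass} is its contribution to \eqref{eq:div}. It \emph{covers} those $x\in[0,1]$ that satisfy \eqref{eq:approx} for one of its denominators.

It suffices to construct, for each $\varepsilon\in(0,\frac12]$, blocks with arbitrarily large least element which have mass $\gg1$ and cover a set of measure $O(\varepsilon)$, with absolute implied constants. Indeed, take disjoint such blocks for $\varepsilon=2^{-1},2^{-2},\dots$ and put $\psi=0$ elsewhere. Then \eqref{eq:div} holds, and $W_\theta(\mathcal R,\psi)$ is null by the Borel--Cantelli lemma.

We first describe the construction for a parameter $w\ge2$ and a parameter $\delta\in(0,\frac12)$. Both will be chosen in \S\ref{ss:avg}.

\subsection{The divisors}\label{ss:div}
Multiply distinct primes larger than $w$ until the product $M$ first satisfies $\varphi(M)/M\le\varepsilon^2$. Then $\varphi(M)/M\ge\varepsilon^2/2$. Let $\tau$ be the number of divisors of $M$, and put
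\[
\mathcal F=\{f\mid M:\varphi(f)/f\le\varepsilon\}.
\]
For each $f\mid M$, at least one of $f$ and $M/f$ lies in $\mathcal F$. Also $1-\omega(M)/w\le\varphi(M)/M\le\frac12$. Hence
\begin{equation}\label{eq:F}
|\mathcal F|\ge\tau/2,\qquad \tau\ge w/2,\qquad \min\mathcal F>w.
\end{equation}

\subsection{The primes}\label{ss:primes}
Say that a prime $p>M$ has \emph{colour} $c\in\{0,\dots,M-1\}$ if
\begin{equation}\label{eq:colour}
|p\theta-pc-Mh|<\delta\quad\text{for some }h\in\mathbb Z.
\end{equation}
A prime has at most one colour $c(p)$, since $pc+Mh$ must be the integer nearest to $p\theta$. Condition \eqref{eq:colour} says that $\|p(\theta-c)/M\|<\delta/M$.

By Vinogradov's theorem \cite{Vi}, the sequence $(p\alpha)_p$ is equidistributed modulo one for every irrational $\alpha$. With the prime number theorem, this shows that the number of primes of each colour in $(2^{i-1},2^i]$ is asymptotic to $\delta2^i/(Mi\log2)$.

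Let $i_0$ be large, with $2^{i_0-1}>M$. For $i\ge i_0$, choose a set $\mathcal B_i\subset(2^{i-1},2^i]$ consisting of exactly $\lfloor\delta2^i/(Mi)\rfloor$ primes of each colour. Put
\[
\beta(p)=2^{-i}\quad(p\in\mathcal B_i),\qquad
\sigma_i=\sum_{p\in\mathcal B_i}\beta(p)\in\Bigl[\frac{\delta}{2i},\frac\delta i\Bigr].
\]
Choose $i_1$ with $1\le\sigma:=\sum_{i_0\le i\le i_1}\sigma_i\le2$. Let $\mathcal B$ be the union of the $\mathcal B_i$ with $i_0\le i\le i_1$, and let $Q=\prod_{p\in\mathcal B}p$. Since $\sum_{p\in\mathcal B}1/p\le4$, we have
\begin{equation}\label{eq:phiQ}
\varphi(Q)/Q\ge e^{-8}.
\end{equation}

\subsection{The redundant numerators}\label{ss:red}
For $P\mid Q$, consider the block
\begin{equation}\label{eq:block}
q=\frac{fP}p,\qquad\psi(q)=\delta\beta(p)\qquad(f\in\mathcal F,\ p\mid P).
\end{equation}
These denominators are distinct and larger than $w$. Call a numerator $a$ \emph{primitive} for $(f,p)$ if $\gcd(a+c(p),f)=1$.

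Suppose that $|qx-a-\theta|<\psi(q)$ and that $a$ is not primitive. Multiplying by $p$, and using $p\beta(p)\le1$ and \eqref{eq:colour}, we get
\[
|fPx-n|<2\delta,\qquad n=p(a+c(p))+Mh.
\]
Some prime $\ell\mid f$ divides $a+c(p)$, and hence divides $n$. Therefore $\|(f/\ell)Px\|<2\delta/w$. So all the non-primitive numerators together cover a set of measure at most
\begin{equation}\label{eq:nonprim}
\lambda\Bigl(\bigcup_{d\mid M}\{x\in[0,1]:\|dPx\|<2\delta/w\}\Bigr)\le\frac{4\delta\tau}w.
\end{equation}

\subsection{The choice of $P$}\label{ss:avg}
Let $\rho_0>0$ be the infimum of $\rho(q,t)$ over all $t$ and all $q$ with $\varphi(q)/q\ge e^{-8}\varepsilon^2/2$. It does not depend on $w$, and by \eqref{eq:phiQ} it is a lower bound for $\rho(q,t)$ whenever $q\mid MQ$. Put $K=16/\rho_0$, take any $w\ge8K/\varepsilon$, and set $\delta=K/|\mathcal F|$. By \eqref{eq:F}, we have $\delta\le\varepsilon/2$, and the bound in \eqref{eq:nonprim} is at most $\varepsilon$. Take $i_0$ so large that $\sum_{i\ge i_0}4/|\mathcal B_i|\le\rho_0/2$.

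For $f\in\mathcal F$, $m\mid Q$ and $p\in\mathcal B$, put
\[
s(f,m,p)=\delta\beta(p)\,\rho(fm,\delta\beta(p)).
\]
Define $s^*(f,m,p)$ in the same way, using the density of those $a\in R(fm,\delta\beta(p))$ that are primitive for $(f,p)$.

As $p$ runs over $\mathcal B_i$, the set $R(fm,\delta\beta(p))$ does not change, while $c(p)$ takes each value modulo $M$ equally often. Each $a$ is therefore primitive for a proportion $\varphi(f)/f\le\varepsilon$ of these primes. Hence
\begin{equation}\label{eq:Z}
\sum_{f\in\mathcal F}\sum_{p\in\mathcal B}s^*(f,m,p)\le\varepsilon Z(m),
\quad\text{where}\quad Z(m)=\sum_{f\in\mathcal F}\sum_{p\in\mathcal B}s(f,m,p).
\end{equation}
We have $\rho_0K\sigma\le Z(m)\le K\sigma$. So the mean $\overline Z$ of $Z(m)$ over $m\mid Q$ satisfies $\overline Z\ge\rho_0K\sigma\ge16$.

The mass of the block \eqref{eq:block} is
\[
\Sigma(P)=\sum_{f\in\mathcal F}\sum_{p\mid P}s(f,P/p,p).
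\]
Define $\Sigma^*(P)$ likewise with $s^*$, and let $\mathbb E$ denote the mean over the divisors of $Q$. The substitution $m=P/p$ gives
\[
\mathbb E\,\Sigma=\mathbb E_m\sum_{f\in\mathcal F}\ \sum_{p\in\mathcal B,\ p\nmid m}s(f,m,p),
\]
and the same identity holds for $\Sigma^*$ and $s^*$. Thus $\mathbb E\,\Sigma^*\le\varepsilon\overline Z$ by \eqref{eq:Z}.

By Chebyshev's inequality, the proportion of $m$ divisible by more than three quarters of the primes in $\mathcal B_i$ is at most $4/|\mathcal B_i|$. Since $s(f,m,\cdot)$ is constant on each $\mathcal B_i$, the double sum in the last display is at least $Z(m)/4$ for all but a proportion $\rho_0/2$ of the $m$. Therefore
\[
\mathbb E\,\Sigma\ge\tfrac14\bigl(\overline Z-\tfrac12\rho_0K\sigma\bigr)\ge\frac{\overline Z}8,
\qquad
\mathbb E\Bigl(\Sigma-\frac{\Sigma^*}{16\varepsilon}\Bigr)\ge\frac{\overline Z}{16}\ge1.
\]

Fix $P$ with $\Sigma(P)-\Sigma^*(P)/(16\varepsilon)\ge1$. The denominators in \eqref{eq:block} for which $s^*\le16\varepsilon s$ then have total mass at least $1$. Each has mass less than $\frac12$, so some of them form a block with mass in $[1,2]$. The primitive numerators of this block cover measure at most $2\sum s^*\le64\varepsilon$, and the others cover measure at most $\varepsilon$. Since $w$ can be arbitrarily large, this proves Theorem~\ref{t:irr}.\qed

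\section{Proof of Theorem \ref{t:sieve}}

\subsection{Necessity}
Irrational shifts are covered by Theorem~\ref{t:irr}. Let $\theta=A/B$, and suppose that the series in \eqref{eq:crit} diverges. We can then carry out \S\ref{ss:div} using only primes that occur in this series. Take the block $\mathcal F$ with
\[
\psi(f)=\delta:=\Bigl(\sum_{f'\in\mathcal F}\rho(f')\Bigr)^{-1}.
\]
Its mass is $1$. By thickness and \eqref{eq:F}, $\delta\tau$ is bounded independently of $w$, and so $\delta<\frac12$ for large $w$.

Among the $a\in R(f)$, those with $\gcd(Ba+A,f)=1$ have proportion
\[
\prod_{\ell\mid f}\Bigl(1-\frac1{\ell-|\Omega_\ell|}\Bigr)\le\frac{\varphi(f)}f\le\varepsilon.
\]
In total they cover measure at most $2\varepsilon$. If instead a prime $\ell\mid f$ divides $Ba+A$, then $|fx-a-\theta|<\delta$ implies $\|B(f/\ell)x\|<B\delta/w$. These numerators cover measure at most $2B\delta\tau/w$, which is less than $\varepsilon$ for large $w$. Assembling blocks as in Section~\ref{s:irr} gives the required $\psi$.

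\subsection{Sufficiency}
We deduce the positive half from the following estimate, which is proved in \S\ref{ss:prop}.

\begin{proposition}\label{p:L2}
For each prime $p$ let $0\in\Gamma_p\subsetneq\mathbb Z/p\mathbb Z$, with $\kappa_p:=|\Gamma_p|\le\kappa$. Let $\psi\ge0$ be finitely supported, put
\[
m(q)=\psi(q)\prod_{p\mid q}(1-\kappa_p/p),
\]
and suppose that $\sum_qm(q)\le C_0$. Let $\mathcal N(x)$ count the pairs $(n,q)$ such that $|qx-n|<\psi(q)$ and $n\bmod p\notin\Gamma_p$ for all $p\mid q$. Then
\[
\int_0^1\mathcal N(x)^2\,dx\ll_{\kappa,C_0}1.
\]
\end{proposition}

Assume \eqref{eq:crit} and \eqref{eq:div}, and let $|\Omega_p|\le\kappa$. Put $p_0=B+2\kappa+2$ and $N=\prod_{p\le p_0}p^2$. Choose $a_0$ such that $a_0\bmod p\notin\Omega_p$ and $p^2\nmid Ba_0+A$ for all $p\le p_0$. This is possible because at most one class modulo $p^2$ violates the second condition.

For $p>p_0$ put $\Omega_p^*=\Omega_p\cup\{-A/B\}$. We use only the numerators
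\begin{equation}\label{eq:sub}
a\equiv a_0\pmod N,\qquad a\bmod p\notin\Omega_p^*\quad(p\mid q,\ p>p_0).
\end{equation}
They lie in $R(q)$ and have density $\rho^*(q)/N$, where
\[
\rho^*(q)=\prod_{p\mid q,\ p>p_0}(1-|\Omega_p^*|/p)\ge2^{-\omega(q)}.
\]
By \eqref{eq:crit}, $\rho^*(q)\gg\rho(q)$. After decreasing $\psi$, we may therefore choose disjoint finite sets $\mathcal Q_1,\mathcal Q_2,\dots$ with $\sum_{q\in\mathcal Q_k}\rho^*(q)\psi(q)=1$. Let $\mathcal N_k(x)$ count the solutions of $|qx-a-\theta|<\psi(q)$ that satisfy $q\in\mathcal Q_k$ and \eqref{eq:sub}.

Put $b=\gcd(Ba_0+A,N)$. For $a$ as in \eqref{eq:sub}, the number $n=(Ba+A)/b$ is an integer coprime to $N$, and the inequality becomes $|q(Bx/b)-n|<B\psi(q)/b$. Apply Proposition~\ref{p:L2} to the restriction of $B\psi/b$ to $\mathcal Q_k$, with
\[
\Gamma_p=\{0\}\quad(p\le p_0),\qquad\Gamma_p=b^{-1}(B\Omega_p^*+A)\quad(p>p_0).
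\]
We have $\mathcal N_k(x)\le\mathcal N(Bx/b)$, and $\mathcal N$ has period $1$. So the functions $\mathcal N_k$ are bounded in $L^2[0,1]$.

We finish with an equidistribution argument of the kind used in \cite{BHV}. By inclusion and exclusion, a real interval $J$ contains $\rho^*(q)\lambda(J)/N+O((\kappa+2)^{\omega(q)})$ integers satisfying \eqref{eq:sub}. Hence, for an interval $I\subseteq[0,1]$, the contribution of $q$ to $\int_I\mathcal N_k$ is
\[
2\rho^*(q)\psi(q)\Bigl(\frac{\lambda(I)}N+O\Bigl(\frac{(2\kappa+4)^{\omega(q)}}q\Bigr)\Bigr).
\]
The error term tends to zero as $q\to\infty$, so $\int_I\mathcal N_k\to2\lambda(I)/N$. By the $L^2$ bound and the density of step functions, the same limit holds for every measurable $I\subseteq[0,1]$. For each $k_0$, the set where $\mathcal N_k$ vanishes for all $k\ge k_0$ is therefore null. Thus $\lambda(W_\theta(\mathcal R,\psi))=1$.

\subsection{Proof of Proposition \ref{p:L2}}\label{ss:prop}
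For a pair $(q,r)$ we always write
\[
g=\gcd(q,r),\qquad q=gu,\qquad r=gv.
\]
We use the main technical theorem of \cite{HVW} in the following form. Let $\psi_1,\psi_2\ge0$ be finitely supported, and put $\mu_i(q)=\psi_i(q)\varphi(q)/q$. Let $0<\varepsilon\le\frac25$, $y>0$, $z\ge1$ and $H\ge0$. Let $\mathcal G$ be the set of pairs with
\[
\max\{v\psi_1(q),u\psi_2(r)\}\le y,\qquad\sum_{p\mid uv,\ p\ge z}\frac1p\ge H.
\]
Then
\begin{equation}\label{eq:HVW}
\sum_{(q,r)\in\mathcal G}\mu_1(q)\mu_2(r)\ll_\varepsilon
y^{1-2\varepsilon}e^{-Hz/2}\Bigl(\sum_q\mu_1(q)\sum_r\mu_2(r)\Bigr)^{1/2+\varepsilon}.
\end{equation}
The theorem in \cite{HVW} has $y=1$, and the general case follows by dividing both functions by $y$.

Below, $\varepsilon>0$ is a small constant depending only on $\kappa$, fixed in Step~4. Implied constants may depend on $\kappa$ and $C_0$, and $q,r$ lie in the support of $\psi$. Put
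\[
S(n)=\sum_{p\mid n}\frac1p,\qquad
L(n)=\sum_{p\mid n,\ \kappa_p\ge2}\frac1p,\qquad
V(n)=\prod_{p\mid n}\frac{p-1}{p-\kappa_p},
\]
and $\psi_0=\psi/V\le\psi$. Then $m(q)=\psi_0(q)\varphi(q)/q$, and
\begin{equation}\label{eq:LV}
L(n)\le\sum_{p\mid n}\frac{\kappa_p-1}p\le\log V(n).
\end{equation}

The fractions counted by $\mathcal N(x)$ are reduced, since $0\in\Gamma_p$. So for two different ones, $n/q$ and $n'/r$, the integer $j=nv-n'u$ satisfies
\[
0<|j|<D:=v\psi(q)+u\psi(r).
\]
We allow $q=r$. If $p\mid g$ and $p\nmid uv$, put
\[
c_p(j)=|v\Gamma_p\cap(u\Gamma_p+j)|,
\]
and put $c_p(j)=0$ for all other primes. If $\kappa_p=1$ and $p\nmid j$, then $c_p(j)=0$. The new difficulty is that, when $\kappa_p\ge2$, arbitrarily large primes can have $c_p(j)>0$.

\medskip
\noindent\emph{Step 1: reduction to good pairs.}
Call $p$ \emph{full} if $c_p(j)=\kappa_p\ge2$. Call the triple $(q,r,j)$, or a pair of fractions giving rise to it, \emph{good} if
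\begin{equation}\label{eq:good}
\sum_{p\text{ full}}\frac1p\le\varepsilon\bigl(L(q)+L(r)\bigr)+\kappa S(j).
\end{equation}
This condition is symmetric in the two fractions. We claim that any $N_0=\lceil\kappa/\varepsilon\rceil+1$ distinct reduced fractions $n_i/q_i$ include a good pair. Write $j_{ik}$ for the value of $j$ for the pair $(i,k)$.

Fix $p$ with $\kappa_p\ge2$. If $p\mid q_i$, write $q_i=p^{e_i}q_i'$ with $p\nmid q_i'$, and define in $\mathbb Z/p\mathbb Z$
\[
Z_i=(n_i-\Gamma_p)/q_i',\qquad \xi_i=n_i/q_i'\in Z_i.
\]
The prime $p$ is full for $(i,k)$ exactly when it divides both denominators and $(e_i,Z_i)=(e_k,Z_k)$. In that case $\xi_i=\xi_k$ implies $p\mid j_{ik}$. In a class of $h$ indices with the same $(e_i,Z_i)$, the $\xi_i$ take at most $\kappa$ values. So at least $h^2/\kappa$ ordered pairs in the class, counting diagonal ones, have $\xi_i=\xi_k$. It follows that
\[
\#\{(i,k):i\ne k,\ p\text{ full}\}\le\kappa\,\#\{i:p\mid q_i\}+\kappa\,\#\{(i,k):i\ne k,\ p\mid j_{ik}\}.
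\]
Divide by $p$ and sum over these primes. The left sides of \eqref{eq:good}, summed over $i\ne k$, total at most
\[
\kappa\sum_iL(q_i)+\kappa\sum_{i\ne k}S(j_{ik}).
\]
This is at most the total of the right sides, because $2\varepsilon(N_0-1)\ge\kappa$. The claim follows.

Averaging over the $N_0$-element subsets of the fractions counted at $x$, we obtain
\begin{equation}\label{eq:turan}
\mathcal N(x)^2\ll\mathcal N(x)+\#\{\text{good pairs of fractions counted at }x\}.
\end{equation}

\medskip
\noindent\emph{Step 2: the overlap estimate.}
We count overlaps in the manner of Pollington and Vaughan \cite{PV}. Modulo translation by $(q,r)$, the solutions of $nv-n'u=j$ are $(n_0+ku,n_0'+kv)$ with $k\bmod g$. By the Chinese remainder theorem, the number that satisfy both sieve conditions is
\[
g\,\frac{m(q)m(r)}{\psi(q)\psi(r)}\prod_{p\mid qr}h_p(j),
\]
where
\[
h_p(j)=\begin{cases}
(1-\kappa_p/p)^{-1}\,\mathbf 1_{j\notin v\Gamma_p},&p\mid u,\\
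(1-\kappa_p/p)^{-1}\,\mathbf 1_{-j\notin u\Gamma_p},&p\mid v,\\
(1-\kappa_p/p)^{-2}\bigl(1-(2\kappa_p-c_p(j))/p\bigr),&p\mid g,\ p\nmid uv.
\end{cases}
\]
Each $h_p$ has period $p$ and mean $1$, and $0\le h_p\le e^{C/p}$ for some $C=C(\kappa)\ge1$. In the third case, $h_p(j)\le\exp(c_p(j)/p+O(p^{-2}))$.

Two intervals overlap in length at most
\[
2\min\{\psi(q)/q,\psi(r)/r\}\le4\psi(q)\psi(r)/(gD).
\]
Since $\int_0^1\mathcal N=2\sum m(q)\ll1$, the bound \eqref{eq:turan} gives
\begin{equation}\label{eq:second}
\int_0^1\mathcal N^2\ll1+\sum_{q,r:\ D>1}\frac{m(q)m(r)}D\sum_{\substack{0<|j|<D\\(q,r,j)\text{ good}}}\prod_{p\mid qr}h_p(j).
\end{equation}

Let $z=2C+2+\frac12\log D$, and put
\begin{align*}
G(j)&=\prod_{p\mid qr,\ p<z}h_p(j),&\Pi&=\exp\Bigl(C\sum_{p\mid uv,\ p\ge z}\frac1p\Bigr),\\
Y_0(j)&=\exp\Bigl(\sum_{z\le p\le D}\frac{c_p(j)}p\Bigr),&Y(j)&=\exp\Bigl(\sum_{p>D}\frac{c_p(j)}p\Bigr).
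\end{align*}
Then $\prod_{p\mid qr} h_p(j)\ll\Pi\,G(j)Y_0(j)Y(j)$. In the rest of this step, sums over $j$ run over $0<|j|<D$.

The function $G$ has mean $1$ and period at most $4^z\ll D$, so $\sum_jG(j)\ll D$. Expanding $Y_0-1$ as a telescoping sum and using Mertens' theorem, we get
\[
G(j)(Y_0(j)-1)\ll\sum_{\substack{z\le\ell\le D\\c_\ell(j)>0}}\frac{(\log\ell)^{C+\kappa}}\ell.
\]
Each $\ell\le D$ has $c_\ell(j)>0$ for $O(D/\ell)$ values of $j$. Hence $\sum_jG(j)Y_0(j)\ll D$. Mertens' theorem also gives $G(j)Y_0(j)\ll(\log2D)^{C+\kappa}$.

For $p>D$, the sum $\sum_jc_p(j)$ is at most $2\kappa^2$, and it vanishes unless $p\mid g$ and $\kappa_p\ge2$. So $\sum_j\log Y(j)\ll L(g)$. Let $Y^*$ be the maximum of $Y(j)$ over the good $j$, with $Y^*=0$ if there are none. Using $Y\le1+Y\log Y$ in \eqref{eq:second}, we conclude that
\begin{equation}\label{eq:two}
\int_0^1\mathcal N^2\ll1+\sum_{q,r:\ D>1}m(q)m(r)\,\Pi\,\Bigl(1+\frac{(\log2D)^{C+\kappa}L(g)Y^*}D\Bigr).
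\end{equation}

\medskip
\noindent\emph{Step 3: the first term.}
For a set $\mathcal E$ of pairs, call $m(\mathcal E)=\sum_{(q,r)\in\mathcal E}m(q)m(r)$ its \emph{weight}. Pairs with $\sum_{p\mid uv,\,p\ge z}1/p<8$ have $\Pi\ll1$ and total weight $O(1)$.

For integers $i\ge0$ and $h\ge8$, consider the pairs with $e^i<D\le e^{i+1}$ for which this sum lies in $[h,h+1)$. They have $z\ge2C+2+i/2$. By \eqref{eq:HVW} with $\psi_1=\psi_2=\psi_0$, their weight is
\[
\ll e^{i-h(C+1+i/4)}\le e^{-i-h(C+1)},
\]
while $\Pi\ll e^{Ch}$. Summing over $i$ and $h$ gives
\begin{equation}\label{eq:first}
\sum_{q,r:\ D>1}m(q)m(r)\,\Pi\ll1.
\end{equation}

\medskip
\noindent\emph{Step 4: the second term.}
For powers of two $X\ge1$ and $T\ge2$, let $\mathcal E$ be the set of pairs with
\[
X\le V(g)<2X,\qquad T/2<D\le T.
\]
On $\mathcal E$ we have $L(g)\le\log2X$ and $Y^*\le(2X)^\kappa$, by \eqref{eq:LV}. If $X$ is bounded or $T>X^{\kappa+1}$, the last factor in \eqref{eq:two} is $O(1)$, and all such pairs are covered by \eqref{eq:first}.

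So assume that $X$ is large and $T\le X^{\kappa+1}$. It suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{(q,r)\in\mathcal E}m(q)m(r)\,\Pi\,Y^*\ll TX^{-\varepsilon},
\end{equation}
since the remaining part of \eqref{eq:two} is then $\ll\sum_X(\log2X)^{C+\kappa+2}X^{-\varepsilon}\ll1$.

As $V(q),V(r)\ge V(g)\ge X$, every pair in $\mathcal E$ satisfies
\begin{equation}\label{eq:y}
\max\{v\psi_0(q),u\psi_0(r)\}\le y:=T/X.
\end{equation}
Hence \eqref{eq:HVW} gives $m(\mathcal E)\ll y^{1-2\varepsilon}\le TX^{-1+2\varepsilon}$.

Next apply \eqref{eq:HVW} with $z$ equal to the constant $z_1=2C+2(\kappa+1)/\varepsilon$. It shows that the pairs in $\mathcal E$ with $h\le S(uv)<h+1$ have weight $\ll Te^{-hz_1/2}$. For these pairs $\Pi Y^*\ll e^{Ch}X^\kappa$. So the pairs with $S(uv)>\varepsilon\log X$ contribute $O(T/X)$ to \eqref{eq:goal}.

We now restrict to pairs with $S(uv)\le\varepsilon\log X$. For them $\Pi\le X^{C\varepsilon}$ and $L(q)+L(r)\le3\log X$. Also $S(j)\ll\log\log X$ for $0<|j|<T$. For good $j$, the bounds \eqref{eq:LV} and \eqref{eq:good} therefore give
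\[
\log Y(j)\le\sum_{p\mid g}\frac{\kappa_p-1}p+\sum_{p\text{ full}}\frac1p\le(1+4\varepsilon)\log X.
\]
The pairs with $Y^*\le X^{1/2}$ contribute $\ll TX^{-1/2+(C+2)\varepsilon}$. Let $\mathcal E'$ be the set of remaining pairs. In Step~5 we show that
\begin{equation}\label{eq:saving}
m(\mathcal E')\ll TX^{-1+5\varepsilon-1/(16\kappa)}.
\end{equation}
Their contribution is then $\ll TX^{(C+9)\varepsilon-1/(16\kappa)}$. Taking $\varepsilon=1/(16\kappa(C+10))$ yields \eqref{eq:goal}.

\medskip
\noindent\emph{Step 5: proof of \eqref{eq:saving}.}
We remove small divisors from $q$ to produce many new pairs, and apply \eqref{eq:HVW} to those. Put $s=(\log X)/(8\kappa)$.

Each pair in $\mathcal E'$ has some $j$ with $0<|j|<D$ and $Y(j)>X^{1/2}$. The primes $\ell>D$ with $c_\ell(j)>0$ then have reciprocal sum at least $4s$. Each of them satisfies $\ell\mid g$, $\ell\nmid uv$, $\kappa_\ell\ge2$ and
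\begin{equation}\label{eq:res}
v\gamma\equiv u\gamma'+j\pmod\ell
\end{equation}
for some $\gamma,\gamma'\in\Gamma_\ell$, not both zero. Call such a prime \emph{resonant} if we can take $\gamma\ne0$. The symmetry $(q,r,j)\mapsto(r,q,-j)$ exchanges $\gamma$ and $\gamma'$. So, at the cost of a factor $2$ in the weight, we may assume that each pair in $\mathcal E'$ comes with a fixed $j$ whose resonant primes have reciprocal sum at least $2s$.

Let $q$ be the first member of such a pair. Since $\sum_{p\le2T}1/p\ll\log\log X$, there is a least $z_q$ for which
\[
P_q=\prod_{p\mid q,\ 2T<p\le z_q}p
\]
has $S(P_q)\ge s$. Then $S(P_q)\le s+1$. Put $k=2s+2$. Let $\mathcal T$ be the set of triples $(q,r,d)$ with
\[
(q,r)\in\mathcal E',\qquad d\mid P_q,\qquad\gcd(d,u)=1,\qquad\omega(d)\le k.
\]
If the divisors of $P_q$ coprime to $u$ are weighted by $1/d$, the mean of $\omega(d)$ is at most $s+1$. By Markov's inequality, each $(q,r)\in\mathcal E'$ satisfies
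\begin{equation}\label{eq:many}
\sum_{d:\,(q,r,d)\in\mathcal T}\frac1d\ge\frac12\prod_{p\mid P_q,\ p\nmid u}\Bigl(1+\frac1p\Bigr)\gg e^sX^{-\varepsilon}.
\end{equation}

Send each triple to the pair $(q',r)$, where $q'=q/d$. Since $d\mid g$ and $\gcd(d,u)=1$, this pair has greatest common divisor $g'=g/d$ and cofactors $u$ and $v'=vd$. We claim that \emph{each pair $(q',r)$ arises from $O((\log X)^2)$ triples}.

For any triple we have $6Td^2\le z_q^{2k+2}$. By Mertens' theorem, the primes dividing $q$ up to this bound have reciprocal sum at most $s+O(\log\log X)$. So the resonant primes $\ell>6Td^2$ have reciprocal sum at least $1$. These primes divide $g'$ and have $\kappa_\ell\ge2$, and $L(g')\le\log2X$. To prove the claim, it is therefore enough to fix $(q',r)$, $\ell$, $\gamma\ne0$ and $\gamma'$, and to show that at most $k+1$ values of $d$ occur with these data and with $6Td^2<\ell$.

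Let $d_1>d_2>\cdots$ be these values, and let $j_1,j_2,\dots$ be the corresponding values of $j$. By \eqref{eq:res},
\[
v'\gamma\,d_i^{-1}\equiv u\gamma'+j_i\pmod\ell,\qquad v'\gamma\not\equiv0\pmod\ell.
\]
As $d_i<\ell$, the $j_i$ are distinct. Moreover $d_i^{-1}$ is an affine function of $j_i$ modulo $\ell$. So for $1<i<h$, the prime $\ell$ divides
\[
\Delta=(j_i-j_h)d_id_h+(j_h-j_1)d_hd_1+(j_1-j_i)d_1d_i.
\]
Since $|\Delta|\le6Td_1^2<\ell$, we have $\Delta=0$. A prime $p\mid d_1$ dividing neither $d_i$ nor $d_h$ would thus divide $j_i-j_h$. This is impossible, because $0<|j_i-j_h|<2T<p$. So each prime factor of $d_1$ fails to divide at most one $d_i$. On the other hand, $d_1$ is squarefree, so each $d_i<d_1$ misses some prime factor of $d_1$. There are therefore at most $\omega(d_1)+1\le k+1$ values, which proves the claim.

Let $\psi_1(q')$ be the maximum of $\psi_0(q)/d$ over the triples with $q/d=q'$, or $0$ if there are none. Put $\mu_1(q')=\psi_1(q')\varphi(q')/q'$. Since
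\[
\frac{\varphi(q)}q\le\frac{\varphi(q')}{q'}\le\frac{\varphi(q)}q\cdot\frac d{\varphi(d)},
\]
we have
\[
\sum_{q'}\mu_1(q')\le\sum_qm(q)\sum_{d\mid P_q}\frac1{\varphi(d)}\ll e^s.
\]
For each triple, take the integer $i\ge0$ with
\[
2^{-i}\psi_1(q')\le\psi_0(q)/d<2^{1-i}\psi_1(q').
\]
Then $m(q)/d\le2^{1-i}\mu_1(q')$, and \eqref{eq:y} gives
\[
\max\{v'2^{-i}\psi_1(q'),\,u\psi_0(r)\}\le y.
\]
For each $i$, apply \eqref{eq:HVW} to $2^{-i}\psi_1$ and $\psi_0$, with $H=0$. Together with \eqref{eq:many} and the claim, this gives
\[
e^sX^{-\varepsilon}m(\mathcal E')\ll\sum_{(q,r,d)\in\mathcal T}\frac{m(q)m(r)}d
\ll(\log X)^2\,y^{1-2\varepsilon}\sum_{i\ge0}(2^{-i}e^s)^{1/2+\varepsilon}.
\]
Since $e^s=X^{1/(8\kappa)}$ and $y^{1-2\varepsilon}\le TX^{-1+2\varepsilon}$, we obtain \eqref{eq:saving}. This proves Proposition~\ref{p:L2}, and with it Theorem~\ref{t:sieve}.\qed

\section{Proof of Theorem \ref{t:CT}}

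Fix $\varepsilon\in(0,\frac12]$, and let $w$ be large in terms of $\theta$ and $\varepsilon$. We use the construction of \S\S\ref{ss:div}--\ref{ss:red} with
\[
P=Q,\qquad\delta=\Bigl(\sum_{f\in\mathcal F}\frac{\varphi(f)}f\Bigr)^{-1}.
\]
By \eqref{eq:F}, we have $\delta\tau\le4/\varepsilon^2$ and $\delta<\frac12$. By \eqref{eq:phiQ}, the block \eqref{eq:block} contributes at least $e^{-8}$ to $\sum\psi(q)\varphi(q)/q$.

We show that under $\mathcal R^\eta$ this block covers measure $O(\varepsilon)$ for every $\eta\in[\varepsilon,1)$. The non-primitive numerators cover at most $\varepsilon$ by \eqref{eq:nonprim}, so only the primitive ones need attention.

Fix $\eta$. For given $f$ and $i$, the denominators $q=fQ/p$ with $p\in\mathcal B_i$ differ by a factor less than $2$. Since $B_{k+2}\ge2B_k$, the rule uses at most three indices $k$ for them. Call $(f,i)$ \emph{regular} if each of these indices satisfies
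\[
\sum_{\ell\mid\gcd(B_k,M)}\frac1\ell\le1.
\]
For such an index, the integers $a$ with $\gcd(B_ka+A_k,f)=1$ have density at most $e^2\varphi(f)/f$. Each of them is primitive for a proportion at most $\varepsilon$ of the primes in $\mathcal B_i$. So the primitive numerators of all regular pairs cover measure at most
\[
2\sum_{f\in\mathcal F}\sum_{i=i_0}^{i_1}3e^2\,\frac{\varphi(f)}f\,\varepsilon\delta\sigma_i\le12e^2\varepsilon.
\]

To treat the other pairs, fix $f\in\mathcal F$ and $\ell\mid M$. Let $I_\ell$ be the set of $i\in[i_0,i_1]$ such that $\ell\mid B_k$ for some index $k$ used for $(f,i)$. As $\theta$ is badly approximable, $B_{k+1}\ll_\theta B_k$. Hence every index used for $(f,i)$ satisfies
\begin{equation}\label{eq:Bk}
\log_2B_k=\eta\bigl(\log_2(fQ)-i\bigr)+O_\theta(1),
\end{equation}
where $\log_2$ is the logarithm to base $2$.

Suppose that $\ell$ divides $B_k$ and $B_{k'}$, with $k<k'$. Then it divides the nonzero integer $A_kB_{k'}-A_{k'}B_k$, whose absolute value is at most $2B_{k'}/B_k$. Thus $B_{k'}/B_k>w/2$. For large $w$, it follows from \eqref{eq:Bk} that two elements of $I_\ell$ at distance at most $\log w$ must come from the same index $k$. By \eqref{eq:Bk} again, their distance is then $O_\theta(1/\varepsilon)$.

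So any $\lfloor\log w\rfloor$ consecutive integers include $O_\theta(1/\varepsilon)$ elements of $I_\ell$. Since $\sigma_i\le\delta/i$, $\sum_{i_0\le i\le i_1}\delta/i\le4$ and $i_0>\log w$, we get
\[
\sum_{i\in I_\ell}\sigma_i\ll_\theta\frac1{\varepsilon\log w}.
\]
If $(f,i)$ is not regular, then the primes $\ell\mid M$ with $i\in I_\ell$ have reciprocal sum greater than $1$. Also $\sum_{\ell\mid M}1/\ell\le\log(2/\varepsilon^2)$. The pairs that are not regular therefore cover measure
\[
\ll_\theta\delta\tau\,\frac{\log(2/\varepsilon^2)}{\varepsilon\log w}.
\]
For large $w$ this measure is at most $\varepsilon$, uniformly in $\eta\in[\varepsilon,1)$.

Now take disjoint blocks for $\varepsilon=2^{-1},2^{-2},\dots$, and put $\psi(q)=2^{-q-1}$ outside them. The series $\sum\psi(q)\varphi(q)/q$ diverges. For each $\eta\in(0,1)$, the bound $O(\varepsilon)$ applies to all but finitely many blocks, and the values of $\psi$ outside the blocks are summable. The Borel--Cantelli lemma gives $\lambda(W_\theta(\mathcal R^\eta,\psi))=0$.\qed

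\end{document}
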